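\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The real Schwarz lemma in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real Schwarz lemma of Besson, Courtois and Gallot provides equivariant maps to manifolds of curvature at most $-1$ whose $p$-Jacobians, for $p\geq 3$, are bounded in terms of a critical exponent alone. We prove such a bound in the missing degree $p=2$, with an absolute constant which we do not optimize. As consequences we bound area dilation under a lower Ricci bound, and we obtain a pointwise Jacobian estimate for products with surface factors.
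\end{abstract}

\maketitle

\section{Introduction}

For a $C^1$ map $F$ between Riemannian manifolds, let $\Jac_pF=\Vert \Lambda^p dF\Vert$ be the largest factor by which $dF$ stretches $p$-dimensional volume. The purpose of this paper is to prove the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\Gamma$ act properly discontinuously by isometries on a connected Riemannian manifold $\tilde Y$, with critical exponent $\delta<\infty$. Let $X$ be a Hadamard manifold of sectional curvature at most $-1$, and let $\rho\colon\Gamma\to\Isom(X)$ be any homomorphism. Then for every $s>\delta$ there is a $\rho$-equivariant $C^1$ map $F\colon\tilde Y\to X$ such that
\[ \Jac_2F(y)\leq Cs^2\qquad\text{for all } y\in\tilde Y. \]
\end{thm}

The critical exponent is the infimum of the $s>0$ for which $\sum_\gamma e^{-sd(y_0,\gamma y_0)}$ converges. When $\Gamma$ is the deck group of the universal cover of a closed manifold $Y$, it is the volume entropy $h(Y)$. The constant $C$ does not depend on either dimension. We assume nothing about the curvature of $\tilde Y$, and no lower curvature bound on $X$.

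\begin{cor}\label{cor:ricci}
Let $Y$ be a closed connected Riemannian $m$-manifold and let $M$ be a complete manifold of sectional curvature at most $-1$. For each $s>h(Y)$, every continuous map $Y\to M$ is homotopic to a $C^1$ map with $\Jac_2\leq Cs^2$. In particular, if $\mathrm{Ric}_Y\geq-(m-1)$, then every homotopy class contains a map with $\Jac_2\leq Cm^2$.
\end{cor}

The maps we construct for different targets can be combined. This gives a second application.

\begin{cor}\label{cor:products}
Let $X_1,\dots,X_k$ be Hadamard manifolds of dimension at least two and sectional curvature at most $-1$. Let $M$ be a closed oriented $n$-manifold which is the quotient of $\prod X_i$ by a subgroup of $\prod\Isom(X_i)$ acting freely and properly discontinuously. Let $Y$ be a closed connected oriented Riemannian $n$-manifold. For each $s>h(Y)$, every continuous map $f\colon Y\to M$ is homotopic to a $C^1$ map with $\Jac_n\leq(2Cs^2/n)^{n/2}$. Consequently
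\[ h(Y)^n\Vol(Y)\geq\Big(\frac{n}{2C}\Big)^{n/2}|\deg f|\,\Vol(M). \]
\end{cor}

Two is the lowest degree in which a statement like Theorem \ref{thm:main} can hold. Indeed, let $Y$ and $M$ be hyperbolic structures on the same closed surface, and pinch a curve in $Y$. The entropy of $Y$ remains $1$, while the best Lipschitz constant of a map homotopic to the identity tends to infinity. Rescaling $Y$ shows that the power $s^2$ is the right one and that $C\geq1$. A product of $n/2$ hyperbolic surfaces has $h^2=n/2$, so the order in $n$ in Corollary \ref{cor:products} is also correct.

We do not determine the best constant. The value analogous to the one known for $p\geq3$ would be $C=1$, and our argument does not decide whether it can be achieved.

\subsection{Background}

Besson, Courtois and Gallot introduced natural maps in their proof of minimal entropy rigidity \cite{BCG95}. To a point of $\tilde Y$ one attaches a measure which decays exponentially with the distance, transports it to $X$, and takes its barycenter, as in the work of Douady and Earle \cite{DE}. In \cite{BCG99} they showed that the resulting maps satisfy
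\[ \Jac_pF\leq\Big(\frac{s}{p-1}\Big)^p\qquad\text{for } p\geq3. \]
This is the real Schwarz lemma. Because it is pointwise, it applies to chains with arbitrary coefficients, a feature exploited by Kapovich \cite{Kap}. Pointwise Jacobian bounds for barycenters also underlie the straightening of Lafont and Schmidt \cite{LS}. See \cite{CFsurvey} for a survey.

The restriction $p\geq3$ reflects a real defect of the barycenter: its $2$-Jacobian is unbounded as a function of the measure (Remark \ref{rmk:failure}). For this reason the natural map estimates for products in \cite{CF,BCG07} exclude hyperbolic planes. The entropy estimates available in degree two are integral ones. They include Katok's sharp inequality for surfaces \cite{Kat}, its proof by a calibration built from the Euler class in \cite{BCG95}, and Merlin's work on the sharp inequality for products consisting only of hyperbolic planes \cite{Mer}. When the domain is itself a closed surface, Moser's theorem \cite{Mos} converts a bound on total area into a pointwise bound. That device is not available in higher dimensions, and to our knowledge no pointwise bound depending only on the critical exponent was known there.

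Our remedy is to change the barycenter. Besides distances to points, we average distances to the geodesic lines through pairs of points. These distances are smoothed at a scale $t$, and $t$ is determined together with the barycenter by a single convex minimization. Estimating location and scale jointly in this way is an idea from robust statistics, due to Huber \cite{Hub}. The passage from a barycenter to an equivariant map is that of Besson, Courtois and Gallot.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes notation and constructs the weights attached to points of $\tilde Y$. Section \ref{sec:geom} gives Hessian estimates for the distance to a point and to a line. In Section \ref{sec:natural} we define the new barycenter and bound its $2$-Jacobian in terms of the two smallest eigenvalues of a Hessian. The heart of the paper is Section \ref{sec:key}, where we show that the product of these two eigenvalues is bounded below. Section \ref{sec:main} deduces Theorem \ref{thm:main} and the corollaries.

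\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a Hadamard manifold of dimension at least two and sectional curvature at most $-1$, with a basepoint $o$. (In dimension one there is nothing to prove.) We give $Z=X\times(0,\infty)$ the product metric. Its points are written $P=(x,t)$ and its tangent vectors $V=(\xi,\tau)$. We identify $\xi\in T_xX$ with the horizontal vector $(\xi,0)$.

Let $\mathcal P\subset\ell^1(\Gamma)$ be the set of probability vectors $a=(a_\gamma)$, with $\Gamma$ acting by $(\alpha a)_\gamma=a_{\alpha^{-1}\gamma}$. A map on $\mathcal P$ is called $C^1$ if it is locally the restriction of a $C^1$ map on an open subset of $\ell^1(\Gamma)$.

The critical exponent enters only through the following standard construction.

\begin{lemma}\label{lem:weights}
For each $s>\delta$ there are an equivariant $C^1$ map $a\colon\tilde Y\to\mathcal P$ and nonnegative quadratic forms $I_y$ on $T_y\tilde Y$ such that
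\[ \Vert d_ya(\eta)\Vert_1^2\leq I_y(\eta)\quad\text{for all }\eta\in T_y\tilde Y,\qquad \tr I_y\leq s^2. \]
\end{lemma}

\begin{proof}
Fix $s'\in(\delta,s)$. A Lipschitz function on a Riemannian manifold can be approximated uniformly by smooth functions, with an arbitrarily small increase in the Lipschitz constant \cite{AFLR}. So there is a smooth function $\beta$ with $|\beta-s'd(\cdot,y_0)|\leq1$ and $|d\beta|\leq s$. Put
\[ \beta_\gamma=\beta\circ\gamma^{-1},\qquad a_\gamma=\frac{e^{-\beta_\gamma}}{\sum_{\alpha}e^{-\beta_\alpha}}. \]
The functions $e^{-\beta_\gamma}$ and their differentials are locally dominated by a summable sequence. Hence $a$ is $C^1$, and it is clearly equivariant. We have
\[ da_\gamma=-a_\gamma\Big(d\beta_\gamma-\sum_\alpha a_\alpha\,d\beta_\alpha\Big). \]
Let $I_y(\eta)$ be the variance of $\gamma\mapsto d_y\beta_\gamma(\eta)$ with respect to $a(y)$. The first inequality follows from Cauchy--Schwarz, and $\tr I_y\leq\sum a_\gamma|d\beta_\gamma|^2\leq s^2$.
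\end{proof}

We will average two kinds of convex function.

\begin{defn}\label{def:functions}
For $z\in X$, let
\[ b_z(x)=\log\cosh d(x,z),\qquad w_z=\nabla b_z. \]
For distinct $z,z'\in X$, let $r=r_{z,z'}$ be the distance to the complete geodesic $\ell$ through $z$ and $z'$. On $Z$ set
\[ R=R_{z,z'}=\sqrt{t^2+r^2},\qquad N=\nabla R. \]
Where $r>0$ we write $\nu=\nabla r$, so that $N=(r\nu/R,\ t/R)$.
\end{defn}

The functions $b_z$ and $r^2$ are smooth on $X$, so $R$ is smooth on $Z$. The vector $w_z$ points away from $z$ and has length $\tanh d(x,z)<1$. The function $R$ is the distance to the convex set $\ell\times\{0\}$ in $X\times\mathbb R$. In particular it is convex and $|N|=1$.

\section{Geometric lemmas}\label{sec:geom}

\subsection{Lower bounds for Hessians}

\begin{lemma}\label{lem:point}
For all $\xi\in T_xX$, we have $\Hess b_z(\xi,\xi)\geq|\xi|^2-\langle w_z,\xi\rangle^2$.
\end{lemma}

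\begin{proof}
By continuity we may assume $x\neq z$. Write $\sigma=d(\cdot,z)$. The Hessian comparison theorem gives $\Hess\sigma(\xi,\xi)\geq\coth\sigma\,(|\xi|^2-d\sigma(\xi)^2)$. Therefore
\[ \Hess b_z(\xi,\xi)\geq(1-\tanh^2\sigma)\,d\sigma(\xi)^2+|\xi|^2-d\sigma(\xi)^2, \]
which is the claim.
\end{proof}

Suppose that $r(x)>0$. Let $u\in T_xX$ be the parallel transport, along the perpendicular from $\ell$ to $x$, of the unit tangent to $\ell$, oriented from $z$ to $z'$. Then $u$ is a horizontal unit vector orthogonal to $\nu$ and to $N$.

\begin{lemma}\label{lem:line}
At a point of $Z$ where $r>0$, every $V=(\xi,\tau)$ satisfies
\begin{align}
\Hess R(V,V)&\geq\frac{r\tanh r}{R}\big(|\xi|^2-\langle\xi,\nu\rangle^2\big),\label{eq:along}\\
\Hess R(V,V)&\geq\frac1R\big(|V|^2-\langle V,N\rangle^2-\langle V,u\rangle^2\big).\label{eq:across}
\end{align}
\end{lemma}

\begin{proof}
Let $\xi'$ be the component of $\xi$ orthogonal to $\nu$ and $u$. We first show that
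\begin{equation}\label{eq:hessr}
\Hess r(\xi,\xi)\geq\tanh r\,\langle\xi,u\rangle^2+\coth r\,|\xi'|^2.
\end{equation}
Since $\nu$ lies in the kernel of $\Hess r$, we may assume $\xi\perp\nu$. Varying $x$ in the direction $\xi$ varies the perpendicular from $\ell$ to $x$. This gives a normal Jacobi field $J$ on $[0,r]$ with $J(r)=\xi$ and $J(0)$ tangent to $\ell$. As $\ell$ is a geodesic, $\langle J'(0),J(0)\rangle=0$. The Jacobi equation and the curvature bound give
\[ \Hess r(\xi,\xi)=\langle J'(r),J(r)\rangle\geq\int_0^r\big(|J'|^2+|J|^2\big). \]
Expand $J$ in a parallel orthonormal frame containing $u$. Every real function $j$ satisfies $\int_0^r(j'^2+j^2)\geq\tanh r\cdot j(r)^2$, and $\tanh r$ can be replaced by $\coth r$ if $j(0)=0$. All components of $J$ other than the $u$-component vanish at $0$, so \eqref{eq:hessr} follows.

Differentiating $R^2=t^2+r^2$ twice gives
\[ \Hess R(V,V)=\frac rR\Hess r(\xi,\xi)+\frac1R\big(\langle\xi,\nu\rangle^2+\tau^2-\langle V,N\rangle^2\big). \]
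The last bracket is nonnegative, because $N$ is a unit vector in the span of $\nu$ and $\partial_t$. Now \eqref{eq:along} follows from \eqref{eq:hessr} and $\coth r\geq\tanh r$. Likewise \eqref{eq:across} follows from \eqref{eq:hessr} and $r\coth r\geq1$.
\end{proof}

\subsection{Angles and regularity}

\begin{lemma}\label{lem:angle}
Where $r_{z,z'}>0$, we have $\langle\nu,w_z\rangle\geq0$ and $\langle\nu,w_{z'}\rangle\geq0$.
\end{lemma}

\begin{proof}
The function $r$ is convex and attains its minimum at $z$. Its derivative at $x$ in the direction of $z$ is therefore nonpositive. The same holds for $z'$.
\end{proof}

\begin{lemma}\label{lem:upper}
On each compact subset of $Z$, the Hessians of $b_z$ and $R_{z,z'}$ are bounded uniformly in $z$ and $z'$.
\end{lemma}

\begin{proof}
Let $P=(x,t)$. Since $R(P)\geq t$, there is a point $P'$ at distance $t$ from $P$ on the shortest segment from $P$ to $\ell\times\{0\}$. Then $R\leq d(\cdot,P')+R(P')$, with equality at $P$. So $0\leq\Hess R\leq\Hess d(\cdot,P')$ at $P$. As $P$ ranges over a compact subset of $Z$, the pair $(P,P')$ stays in a compact set disjoint from the diagonal of $X\times\mathbb R$. This bounds $\Hess R$.

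The same argument bounds $\Hess d(\cdot,z)$, and hence $\Hess b_z$, where $d(x,z)\geq1$. Where $d(x,z)\leq1$, use compactness and the smoothness of $(x,z)\mapsto b_z(x)$.
\end{proof}

The bounds in Lemma \ref{lem:upper} depend on $X$. They serve only to justify differentiation and do not affect the constant $C$.

\section{The barycenter and its Jacobian}\label{sec:natural}

Let $\mu$ be a probability measure on $X$ which is absolutely continuous with respect to volume. We write $\PP$ and $\E$ for probability and expectation when $z$ and $z'$ are independent with law $\mu$. Almost surely $z\neq z'$. For each fixed $x$ we also have $r_{z,z'}(x)>0$ almost surely, since $\dim X\geq2$.

\begin{defn}\label{def:psi}
For $x\in X$ and $t\geq0$, set
\[ \Psi_\mu(x,t)=\E\big[R_{z,z'}(x,t)-R_{z,z'}(o,1)\big]+2\,\E\big[b_z(x)-b_z(o)\big]+\frac{t^2}{2}-\frac t4. \]
\end{defn}

The expectations exist because $R_{z,z'}$ and $b_z$ are $1$-Lipschitz. Changing $o$ only adds a constant.

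\begin{lemma}\label{lem:min}
The function $\Psi_\mu$ is $C^2$ on $Z$, with positive definite Hessian. It has a unique minimum point on $X\times[0,\infty)$, and this point lies in $Z$.
\end{lemma}

\begin{proof}
The regularity follows from Lemma \ref{lem:upper} and dominated convergence. The Hessian is
\begin{equation}\label{eq:Q}
Q(V,V)=\E\big[\Hess R(V,V)\big]+2\,\E\big[\Hess b_z(\xi,\xi)\big]+\tau^2.
\end{equation}
Each of the three terms is nonnegative. Their sum is positive definite by Lemma \ref{lem:point}, since $|w_z|<1$.

Choose a ball about $o$ of $\mu$-measure at least $9/10$. For $z$ in this ball, $b_z(x)-b_z(o)\geq d(x,o)-O(1)$. For every $z$, this difference is at least $-d(x,o)$. Hence the second term of $\Psi_\mu$ is at least $\frac85d(x,o)-O(1)$. The first term is at least $-d(x,o)-|t-1|$. Thus $\Psi_\mu$ tends to $+\infty$ at infinity and attains its minimum.

At a point $(x,0)$, the right derivative of $\Psi_\mu$ in $t$ equals
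\[ \PP\big(r_{z,z'}(x)=0\big)-\tfrac14=-\tfrac14. \]
So every minimum point lies in $Z$, where $\Psi_\mu$ is strictly convex.
\end{proof}

If $(x,t)$ is the minimum point, we call $x$ the \emph{barycenter} of $\mu$ and $t$ its \emph{scale}. At this point
\begin{equation}\label{eq:crit}
\E[N]+2\,\E[w_z]=\big(\tfrac14-t\big)\partial_t.
\end{equation}
The horizontal and vertical parts of \eqref{eq:crit} give
\begin{equation}\label{eq:balance}
\big|\E[w_z]\big|\leq\tfrac12,\qquad \E[t/R]=\tfrac14-t.
\end{equation}
In particular $t<1/4$. Let $q_1(\mu)\leq q_2(\mu)$ be the two smallest eigenvalues of $Q$ at the minimum point.

Now let $\lambda$ be the normalized volume measure on the unit ball about $o$. For $a\in\mathcal P$, put $\mu_a=\sum_\gamma a_\gamma\,\rho(\gamma)_*\lambda$, and let $\Phi(a)$ be the barycenter of $\mu_a$. By uniqueness of the minimum, $\Phi\colon\mathcal P\to X$ is $\rho$-equivariant.

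\begin{prop}\label{prop:jac}
The map $\Phi$ is $C^1$. For $a\in\mathcal P$ and $v,v'\in\ell^1(\Gamma)$ of sum zero,
\[ |d_a\Phi(v)\wedge d_a\Phi(v')|\leq\frac{16\,\Vert v\Vert_1\Vert v'\Vert_1}{q_1(\mu_a)\,q_2(\mu_a)}. \]
\end{prop}

\begin{proof}
The gradient of $\Psi_{\mu_a}$ at $P\in Z$ has the form
\[ G(a,P)=\sum_{\gamma,\gamma'}a_\gamma a_{\gamma'}N_{\gamma,\gamma'}(P)+2\sum_\gamma a_\gamma W_\gamma(P)+\big(t-\tfrac14\big)\partial_t, \]
where $N_{\gamma,\gamma'}$ and $W_\gamma$ are the averages of $N$ and $w_z$ over the corresponding translates of $\lambda$. These are $C^1$ vector fields of length at most $1$. By Lemma \ref{lem:upper}, their covariant derivatives are locally bounded, uniformly in $\gamma$ and $\gamma'$. Hence the formula defines a $C^1$ map on $\ell^1(\Gamma)\times Z$.

At the minimum point $P(a)$ of $\Psi_{\mu_a}$, the derivative of $G$ in $P$ is $Q$, which is invertible. By convexity, $P(a)$ is the only zero of $G(a,\cdot)$ when $a\in\mathcal P$. The implicit function theorem now shows that $P(a)$ is $C^1$ in $a$, with
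\[ d_aP(v)=-Q^{-1}\,\partial_aG(v),\qquad |\partial_aG(v)|\leq4\Vert v\Vert_1. \]
The operator $\Lambda^2Q^{-1}$ has norm $1/(q_1q_2)$, and the projection $Z\to X$ does not increase areas.
\end{proof}

\begin{rmk}\label{rmk:failure}
The following example motivates Definition \ref{def:psi}; it is not used in the proof. On the boundary of the upper half-plane, put mass $\frac12-\kappa$ at $\infty$ and divide the remaining mass equally between $-1$ and $1$. The classical barycenter is $iy$, with $y=(2\kappa)^{-1/2}$. Changing $\kappa$ moves it vertically at hyperbolic speed of order $y^2$. Transferring mass between $-1$ and $1$ moves it horizontally at speed of order $1/y$. Its $2$-Jacobian therefore has order $y$ and is unbounded.

At this height the ideal triangle has width $\theta\asymp1/y$, and Busemann functions have convexity of order only $\theta^2$ along the cusp. By contrast, when $r$ and $t$ are both of order $\theta$, Lemma \ref{lem:line} provides convexity of order $\theta$ along a line and of order $1/\theta$ in the directions orthogonal to $N$ and $u$. These two orders cancel. The role of the variable $t$ is to find the width $\theta$ for an arbitrary measure.
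\end{rmk}

\section{The two smallest eigenvalues}\label{sec:key}

\begin{prop}\label{prop:key}
There is an absolute constant $c>0$ such that $q_1(\mu)\,q_2(\mu)\geq c$ for every $X$ and every absolutely continuous probability measure $\mu$ on $X$.
\end{prop}

The proof compares two numbers. When $q_1q_2$ is small, a proportion of at least about $3/8$ of the lines pass very close to the barycenter. On the other hand, the right side of \eqref{eq:crit} has length less than $1/4$. We use this discrepancy twice: first to bound the scale, and then to reach a contradiction.

\begin{proof}
Suppose not. Then there is a sequence of pairs $(X,\mu)$, possibly of varying dimension, along which $q_1q_2\to0$. We omit the index, and all limits are taken along this sequence. Every function is evaluated at the minimum point $(x,t)$ of $\Psi_\mu$.

For uniformly bounded random variables or vectors $A,B$ and an event $\mathcal E$, we say that \emph{$A\approx B$ on $\mathcal E$} if $\E[\,|A-B|\,\mathbf 1_{\mathcal E}]\to0$. When no event is named, $\mathcal E$ is the whole probability space.

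By \eqref{eq:Q} and Lemma \ref{lem:point},
\begin{equation}\label{eq:Qpoints}
Q(V,V)\geq2\,\E\big[|\xi|^2-\langle w_z,\xi\rangle^2\big]+\tau^2.
\end{equation}
The nonnegative form $\E[w_z\otimes w_z]$ has trace at most $1$, so at most one of its eigenvalues exceeds $1/2$. Hence $q_2\geq1$, and so $q_1\to0$. Set $\varepsilon=\sqrt{q_1/q_2}$. Then
\begin{equation}\label{eq:eps}
\varepsilon\to0,\qquad \frac{q_1}{\varepsilon}=\varepsilon q_2=\sqrt{q_1q_2}\to0.
\end{equation}
Let $V_i=(\xi_i,\tau_i)$, for $i=1,2$, be orthonormal eigenvectors for $q_1$ and $q_2$.

\medskip
\noindent\emph{Step 1: many pairs lie on opposite sides of $x$.}
By \eqref{eq:Qpoints}, $\tau_1\to0$. Thus $e=\xi_1/|\xi_1|$ is eventually defined, and $|V_1-e|\to0$. The same inequality gives $\langle w_z,e\rangle^2\approx1$. Since $|w_z|<1$, it follows that $w_z\approx e$ on the event $\langle w_z,e\rangle>0$, and $w_z\approx-e$ on its complement.

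Let $\alpha=\PP(\langle w_z,e\rangle>0)$. By \eqref{eq:balance}, $|2\alpha-1|\leq\frac12+o(1)$. Let $\mathcal C$ be the event that exactly one of $\langle w_z,e\rangle$ and $\langle w_{z'},e\rangle$ is positive. By independence,
\[ \PP(\mathcal C)=2\alpha(1-\alpha)\geq\tfrac38-o(1). \]
Lemma \ref{lem:angle} gives
\[ -|w_z-e|\leq\langle\nu,e\rangle\leq|w_{z'}+e|, \]
and the same with $z$ and $z'$ exchanged. Therefore $\langle\nu,e\rangle\approx0$ on $\mathcal C$.

\medskip
\noindent\emph{Step 2: the scale is $o(\varepsilon)$.}
Write $D=r\tanh r/R$. Applying \eqref{eq:along} to $V_1$, and using \eqref{eq:Q} and \eqref{eq:eps}, we get
\begin{equation}\label{eq:D}
\E\big[D\,(1-\langle\nu,e\rangle^2)\big]\leq q_1/|\xi_1|^2=o(\varepsilon).
\end{equation}
By Step 1, the event $\mathcal C\cap\{\langle\nu,e\rangle^2\leq\frac12\}$ has probability at least $\frac38-o(1)$. By Markov's inequality there are numbers $\omega\to0$ and events $\mathcal A$ with
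\[ \PP(\mathcal A)\geq\tfrac38-o(1),\qquad D\leq\omega\varepsilon\ \text{ on }\mathcal A. \]
Since $t<1/4$, we have $D>1/2$ whenever $r\geq1$. So eventually $r<1$ on $\mathcal A$. There $\tanh r\geq r/2$, and hence
\begin{equation}\label{eq:rsmall}
r^2\leq2\omega\varepsilon R\qquad\text{on }\mathcal A.
\end{equation}

Suppose that $t\geq\kappa\varepsilon$ along a subsequence, for some fixed $\kappa>0$. As $R\geq t$, inequality \eqref{eq:rsmall} gives $r^2/R^2\leq2\omega/\kappa$ on $\mathcal A$. So $t/R\to1$ uniformly on $\mathcal A$, and $\E[t/R]\geq\frac38-o(1)$. This contradicts \eqref{eq:balance}. We conclude that $t=o(\varepsilon)$.

\medskip
\noindent\emph{Step 3: only nearby lines contribute to \eqref{eq:crit} transversally to $V_1$.}
Let $\mathcal N$ be the event $R\leq\varepsilon$. On $\mathcal A$ we have $R^2\leq t^2+2\omega\varepsilon R$, so $R\leq t+2\omega\varepsilon=o(\varepsilon)$. Thus eventually $\mathcal A\subset\mathcal N$, and
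\begin{equation}\label{eq:near}
\PP(\mathcal N)\geq\tfrac38-o(1).
\end{equation}

On the complement $\mathcal N^c$, Step 2 shows that $t/R\to0$ uniformly. In particular, eventually $r\geq R/2>\varepsilon/2$ there, so that $D\geq\frac12\tanh(\varepsilon/2)\geq\varepsilon/8$. By \eqref{eq:D}, $\langle\nu,e\rangle^2\approx1$ on $\mathcal N^c$. It follows that $\langle N,V_1\rangle^2\approx1$ on $\mathcal N^c$, and hence that $\langle N,V_2\rangle\approx0$ on $\mathcal N^c$. By Step 1 we also have $\langle w_z,V_2\rangle\approx0$.

Taking the inner product of \eqref{eq:crit} with $\partial_t$ and with $V_2$, and using $t\to0$, we obtain
\begin{align}
\E\big[(t/R)\,\mathbf 1_{\mathcal N}\big]&=\tfrac14+o(1),\label{eq:vert}\\
\E\big[\langle N,V_2\rangle\,\mathbf 1_{\mathcal N}\big]&=\tfrac14\tau_2+o(1).\label{eq:second}
\end{align}

\medskip
\noindent\emph{Step 4: the gradients of the nearby lines all point the same way.}
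Apply \eqref{eq:across} to $V_i$. Since $1/R\geq1/\varepsilon$ on $\mathcal N$,
\[ \E\big[(1-\langle V_i,N\rangle^2-\langle V_i,u\rangle^2)\,\mathbf 1_{\mathcal N}\big]\leq\varepsilon q_i\to0\qquad(i=1,2). \]
The integrands are nonnegative, because $N$ and $u$ are orthonormal. Therefore
\begin{equation}\label{eq:plane}
\langle V_i,N\rangle^2+\langle V_i,u\rangle^2\approx1\quad\text{on }\mathcal N\qquad(i=1,2).
\end{equation}
Let $\Pi$ be the plane spanned by $V_1$ and $V_2$. Summing \eqref{eq:plane} over $i$ shows that
\[ \dist(N,\Pi)^2+\dist(u,\Pi)^2\approx0\quad\text{on }\mathcal N. \]
Now compare the vertical components of $N$ and $u$ with those of their projections to $\Pi$. Since $\tau_1\to0$ and $u$ is horizontal, we find
\begin{equation}\label{eq:components}
t/R\approx\tau_2\langle N,V_2\rangle\quad\text{and}\quad0\approx\tau_2\langle u,V_2\rangle\qquad\text{on }\mathcal N.
\end{equation}

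The first relation and \eqref{eq:vert} give $|\tau_2|\geq\frac14-o(1)$. Replacing $V_2$ by $-V_2$ if necessary, we may assume $\tau_2\geq1/5$. The second relation then gives $\langle u,V_2\rangle\approx0$ on $\mathcal N$, so $\langle N,V_2\rangle^2\approx1$ on $\mathcal N$ by \eqref{eq:plane}. Since $t/R>0$, the first relation in \eqref{eq:components} also shows that the negative part of $\langle N,V_2\rangle$ is $\approx0$ on $\mathcal N$. Hence
\[ \langle N,V_2\rangle\approx1\quad\text{on }\mathcal N. \]
Substituting this in \eqref{eq:second} gives $\PP(\mathcal N)\leq\frac14+o(1)$, which contradicts \eqref{eq:near}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Set $C=8/c$, where $c$ is the constant of Proposition \ref{prop:key}. Propositions \ref{prop:jac} and \ref{prop:key} together give the following statement, in which the domain $\tilde Y$ plays no part.

\begin{thm}\label{thm:bar}
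Let $\Gamma$ be a countable group, let $X$ be a Hadamard manifold of sectional curvature at most $-1$, and let $\rho\colon\Gamma\to\Isom(X)$ be a homomorphism. There is a $\rho$-equivariant $C^1$ map $\Phi\colon\mathcal P\to X$ such that
\[ |d_a\Phi(v)\wedge d_a\Phi(v')|\leq2C\,\Vert v\Vert_1\Vert v'\Vert_1 \]
for all $a\in\mathcal P$ and all $v,v'\in\ell^1(\Gamma)$ of sum zero.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a\colon\tilde Y\to\mathcal P$ be the map of Lemma \ref{lem:weights}, and put $F=\Phi\circ a$. This map is $C^1$ and $\rho$-equivariant. For orthonormal $\eta,\eta'\in T_y\tilde Y$,
\[ |dF(\eta)\wedge dF(\eta')|\leq2C\sqrt{I_y(\eta)I_y(\eta')}\leq C\big(I_y(\eta)+I_y(\eta')\big)\leq Cs^2.\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ricci}]
Lift the given map to the universal covers, and apply Theorem \ref{thm:main} to the induced homomorphism of deck groups. The lift and $F$ are equivariantly homotopic along geodesics. So $F$ descends to a map in the given homotopy class. If $\mathrm{Ric}_Y\geq-(m-1)$, then $h(Y)\leq m-1$ by Bishop's volume comparison, and we may take $s=m$.
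\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
Let $\Gamma=\pi_1(Y)$, and let $\rho_i\colon\Gamma\to\Isom(X_i)$ be the components of $f_*$. Let $\Phi_i$ be the map given by Theorem \ref{thm:bar} for $\rho_i$. Using the same weights $a$ for every factor, put $F_i=\Phi_i\circ a$ and $F=(F_1,\dots,F_k)$. As above, $F$ descends to a map homotopic to $f$.

Fix $y\in\tilde Y$. If $I_y$ is degenerate, then $d_ya$ has a nonzero kernel and $\Jac_nF(y)=0$. Otherwise, give $T_y\tilde Y$ the inner product $I_y$, and let $\sigma_1\geq\sigma_2\geq\cdots$ be the singular values of $d_yF_i$ with respect to it. Lemma \ref{lem:weights} and Theorem \ref{thm:bar} give $\sigma_1\sigma_2\leq2C$, and hence $\sigma_j\leq\sqrt{2C}$ for $j\geq2$. Since $n_i=\dim X_i\geq2$, we obtain
\[ \det(dF_i\,dF_i^*)=(\sigma_1\cdots\sigma_{n_i})^2\leq(2C)^{n_i}. \]
The determinant of a positive semidefinite block matrix is at most the product of the determinants of its diagonal blocks. So $\det(dF\,dF^*)\leq(2C)^n$. Returning to the Riemannian metric of $Y$,
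\[ \Jac_nF(y)\leq(2C)^{n/2}\sqrt{\det I_y}\leq\Big(\frac{2C\tr I_y}{n}\Big)^{n/2}\leq\Big(\frac{2Cs^2}{n}\Big)^{n/2}. \]
Finally, $|\deg f|\Vol(M)\leq\int_Y\Jac_nF$. Letting $s$ decrease to $h(Y)$ gives the stated inequality.
\end{proof}

\end{document}
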